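\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathsf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\gap}{gap}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\title{The limit shape of first passage percolation is\\ uniformly convex of power type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study i.i.d.\ first passage percolation on $\Z^d$, $d\ge2$, for a class of smooth weight distributions that contains the exponential, Gamma and uniform laws. We prove that the limit shape is uniformly convex with a modulus of power type. It follows that geodesics have wandering exponent strictly below $1$ in every direction, that every infinite geodesic has an asymptotic direction, and that every direction is that of an infinite geodesic. Newman \cite{Ne} obtained the last two statements under a curvature hypothesis that has not been verified for any distribution. The proof goes through a polynomial lower bound on the variance of travel times.
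\end{abstract}

\section{Introduction}
\textbf{First passage percolation.} Fix $d\ge2$, write $|\cdot|$ for the sup norm and set $\B_m=[-m,m]^d\cap\Z^d$. Each edge $e$ of $\Z^d$ carries a weight $t_e=\psi(\omega_e)$, where the $\omega_e$ are independent standard Gaussian variables. We assume throughout that
\begin{equation}\label{eq:H}
\psi:\R\to(0,\infty)\text{ is }C^2,\qquad \psi'>0,\qquad \psi''\le K\text{ for some }K\ge1 .
\end{equation}
This covers the exponential law (the Eden--Richardson model), the Gamma laws, and every law with a positive $C^1$ density on a compact interval of $[0,\infty)$. The time $T(\pi)$ of a path is the sum of its weights. The travel time $T(x,y)$ is the least time of a path from $x$ to $y$, and it is attained by an almost surely unique geodesic $\gamma(x,y)$. By the shape theorem \cite{CD}, $T(0,z)=\mu(z)+o(|z|)$ for a norm $\mu$. The unit ball of $\mu$ is the limit shape.

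\textbf{Fluctuations of the travel time.} Kesten \cite{Ke} showed that $\Var T(0,z)\le C|z|$. Benjamini, Kalai and Schramm \cite{BKS} gained a factor $\log|z|$ for two-valued weights. Their bound was extended in \cite{BR,DHS}, and by Dembin \cite{De} to the graph distance in supercritical percolation. A power of $|z|$ has been gained in rotationally invariant models \cite{BSS,AB}, whose limit shape is a Euclidean ball. On the lattice, the general lower bounds we know of are of order $\log|z|$ for $d=2$ \cite{NP} and constant for $d\ge3$ \cite{Ke}.

\textbf{Geodesics and the limit shape.} Variance bounds say little about geodesics until one knows that a detour has a price, and this is a question about the convexity of $\mu$. Newman and Piza \cite{NP} bounded the wandering exponent by $3/4$ in directions where the shape is curved. Newman \cite{Ne} described the directions of infinite geodesics when the shape is uniformly curved. Much of the subject is conditional on such hypotheses \cite{ADH}. A recent manuscript of OpenAI \cite{OAI} proves strict convexity, without a modulus, for exponential weights in the plane. We know of no corresponding published result for $d\ge3$. Our main theorem gives a polynomial modulus in every dimension.

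\begin{thm}\label{thm:main}
Assume \eqref{eq:H}. There exist $c>0$ and $\kappa\in[2,\infty)$, depending on $d$ and $\psi$, such that for all $x,y\in\R^d$ with $\mu(x)=\mu(y)=1$,
\[\mu\Big(\frac{x+y}2\Big)\le 1-c\,|x-y|^{\kappa}.\]
\end{thm}

A modulus of power type is enough to run Newman's argument.

\begin{thm}\label{thm:geo}
Assume \eqref{eq:H} and set $\xi=1-1/(3\kappa)<1$.
\begin{enumerate}
\item[(a)] For all large $z$, with probability at least $1-e^{-c|z|^{0.1}}$, the geodesic $\gamma(0,z)$ stays within distance $|z|^\xi$ of the segment $[0,z]$.
\item[(b)] Almost surely, every infinite geodesic $(x_i)_{i\ge0}$ has a direction $u$, with $|x_i/|x_i|-u|=O(|x_i|^{\xi-1})$.
\item[(c)] Almost surely, for every vertex $x$ and every direction $u$, some infinite geodesic from $x$ has direction $u$.
\end{enumerate}
\end{thm}

In \cite{OAI}, a flat face is excluded by building paths along two directions near its ends and showing that their defect against a Busemann cocycle would contract from scale to scale. The same manuscript rules out fast crossings of thin strips by independent parallel trials. We also use two extreme directions and parallel trials, but no cocycle and no planarity.

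Our argument is as follows. To each energy $\Delta$ we associate the length $m$ over which a path can gain $\Delta$ at bounded entropy cost. If the shape is almost flat at this scale, paths in one extreme direction stay in a thin slab. Short steps in the other extreme direction lead cheaply to independent copies of the slab, so thin paths cannot gain. A variant of Alexander's method \cite{Al} then shows that they cost almost nothing. With such cheap steps any gain could be collected repeatedly, which is impossible.

Alexander's method loses the entropy of the endpoints, of order $\log m$. We remove this loss by blurring the endpoints with random steps of geodesics at smaller scales. This replaces the chaining of \cite{BSS,AB}, which uses the round shape. The blur has bounded entropy per scale, at most scales, provided $m\le\Delta^C$. That bound comes from the next result.

\begin{thm}\label{thm:var}
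Assume \eqref{eq:H}. There exists $c>0$ such that $\Var T(0,z)\ge|z|^c$ for all large $z\in\Z^d$.
\end{thm}

If the variance were subpolynomial, the gap between the geodesic and its best competitor would be constant over a long range of scales. One could then slow the geodesic in one slab without moving it. This would lower its conditional log-likelihood at all later scales, and we show that such a persistent step cannot occur. The opposition between rigidity and tolerance is familiar from point processes \cite{GP}, and small shifts of the weights are a standard source of fluctuation bounds \cite{BC,DEP}.

\begin{rk}
The proofs are by contradiction and give no explicit exponent. In particular, we do not reach the conjectured value $\kappa=2$. The graph distance of \cite{De} is not covered. Some regularity of the weights is needed, since a large atom at the bottom of the support creates a flat piece \cite{DL}.
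\end{rk}

Section \ref{sec:back} collects the tools. Section \ref{sec:proofs} proves the three theorems; the proof of Theorem \ref{thm:var} does not use the other two. Constants $c,C$ depend only on $d$ and $\psi$.

\section{Background}\label{sec:back}
\subsection{Background on first passage percolation}
Since $0\le\psi(x)+u\psi'(x)+Ku^2/2$ for all $u$, we have $\psi'^2\le2K\psi$. Hence, for every finite set of edges $E$,
\begin{equation}\label{eq:lip}
\|\nabla T(E)\|_2^2\le 2K\,T(E),
\end{equation}
and $\sqrt{T(E)}$ and $\sqrt{T(x,y)}$ are Lipschitz functions of $\omega$. Also $\psi(x)\le C(1+x^2)$. Chernoff's inequality and a union bound over paths give the next lemma, which implies $\E e^{c|\gamma(0,z)|}\le e^{C|z|}$. Here $|\gamma|$ is the number of edges.

\begin{lem}\label{lem:peierls}
There is $a>0$ such that, with probability at least $1-2e^{-m}$, every self-avoiding path $\pi$ of $m$ edges from $0$ satisfies $T(\pi)\ge am$ and $\sum_{e\in\pi}\omega_e^2\le m/a$.
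\end{lem}

\begin{thm}[Alexander \cite{Al}]
For $|y|\ge2$, $\mu(y)\le\E T(0,y)\le\mu(y)+C|y|^{1/2}\log|y|$.
\end{thm}

Gaussian concentration of $\sqrt T$ gives $\Prb(|T(0,y)-\E T(0,y)|\ge u)\le Ce^{-cu^2/(|y|+u)}$. So for large $n$, with probability at least $1-e^{-cn^{0.1}}$,
\begin{equation}\label{eq:shape}
|T(x,y)-\mu(y-x)|\le n^{0.6}\qquad\text{for all }x,y\in\B_{n^{1.1}}.
\end{equation}
We also use the \emph{maximal inequality}: if $x_1,\dots,x_n\ge0$, at most $\lambda^{-1}\sum_i x_i$ indices $u$ satisfy $x_{u-m+1}+\dots+x_u>\lambda m$ for some $m$.

\subsection{Concentration inequalities}
The next lemma says that the lower tail controls both tails. It adapts a convexity property due to Chen \cite{Chen}.

\begin{lem}\label{lem:conv}
Let $f$ be a constant plus the least time of a path between two given points inside a finite box. Let $0<\lambda\le1/K$ and $L=\log\E e^{-\lambda f}$. Then
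\[\log\E e^{\frac\lambda4(\frac12\E f-f)}\le L/8,\qquad \log\E e^{\frac\lambda4(f-2\E f)}\le L/4 .\]
\end{lem}
\begin{proof}
We use the Bou\'e--Dupuis formula \cite{BD,HW}: if $F$ and $e^F$ are integrable, then
\[\log\E e^{F}=\sup_u\{\E F(B_1+V)-c(u)/2\}.\]
Here $B$ is a Brownian motion, $u$ ranges over adapted drifts, $V=\int_0^1u$ and $c(u)=\E\int_0^1\|u\|_2^2<\infty$. In particular, $\lambda\E f(B_1+V)\ge-L-c(u)/2$ for every $u$. The function $f-K\|\cdot\|_2^2/2$ is concave, so
\[f(x+V)\ge\tfrac12f(x)+\tfrac12f(x+2V)-\tfrac K2\|V\|_2^2,\qquad f(x+V)\le2f(x)-f(x-V)+K\|V\|_2^2 .\]
Using the drifts $2u$ and $-u$, we get
\[-\tfrac\lambda4\E f(B_1+V)\le-\tfrac\lambda8\E f+\tfrac L8+\tfrac38c(u),\qquad \tfrac\lambda4\E f(B_1+V)\le\tfrac\lambda2\E f+\tfrac L4+\tfrac38c(u).\]
Apply the formula to $\mp\lambda f/4$.
\end{proof}

Let $X$ be a finite set of edges and $\zeta$ an independent copy of $\omega$. Set $\omega^\alpha=\omega\cos\alpha+\zeta\sin\alpha$ on $X$ and $\omega^\alpha=\omega$ elsewhere. On $X$, the derivative of $\omega^\alpha$ in $\alpha$ is a standard Gaussian vector independent of $\omega^\alpha$. Hence, for $f$ locally Lipschitz in the coordinates of $X$,
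\begin{equation}\label{eq:rot}
\Prb\big(f(\omega^\alpha)\text{ crosses }[a,b]\text{ during }\alpha\in[0,\theta]\big)\le\frac{\theta}{b-a}\,\E\big[\|\nabla_Xf\|_2\ind_{a<f<b}\big].
\end{equation}
The Gaussian covariance formula (see \cite{Ch}), applied given the weights outside $X$, yields
\begin{equation}\label{eq:cov}
\Var f\ge\int_0^{\pi/2}\sin\alpha\;\E\langle\nabla_Xf(\omega),\nabla_Xf(\omega^\alpha)\rangle\,d\alpha .
\end{equation}

We write $H(\cdot)$ for Shannon entropy, $H(\cdot|\Prb)$ for relative entropy and $I$ for mutual information. We use the entropy inequality $\E_\Q F\le H(\Q|\Prb)+\log\E e^F$. We also use Ruzsa's inequality \cite{Ru}: for independent finitely supported lattice vectors,
\begin{equation}\label{eq:ruzsa}
H(X_1-X_2)\le H(X_1+X_3)+H(X_2+X_3)-H(X_3).
\end{equation}

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:main}}
Let $h$ be a linear form whose maximum on the limit shape is $1$. No constant below depends on $h$. Set
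\[g=\mu-h,\qquad U(x,y)=T(x,y)-h(y-x),\qquad \Lambda(\lambda)=\sup_{y\ne0}|y|^{-1}\log\E e^{-\lambda U(0,y)} .\]
Then $g$ is convex and homogeneous, $U$ satisfies the triangle inequality, and $\E U(0,y)\ge g(y)\ge0$. By Jensen's inequality, $\Lambda$ is nonnegative and nondecreasing.

Let $C_1$ be a large integer, fixed in the proof of Lemma \ref{lem:sample}. For $|y-x|\le2m$, define $U_m(x,y)\ge U(x,y)$ by restricting paths to $x+\B_{C_1m}$. Put
\[\bar U_m(y)=\E U_m(0,y),\qquad L_m(\lambda,y)=\log^+\E e^{-\lambda U_m(0,y)}\le2m\Lambda(\lambda).\]

A \emph{sample at scale $m$} consists of a law $\Q$ for $\omega$ and points $u_0=0,u_1,\dots,u_M$ that are functions of $\omega$. We require that $|u_{i+1}-u_i|\le m$, that either $M=1$ or the points are pairwise at distance at least $m$, and that
\[H(\Q|\Prb)+H(M)\le2\E_\Q M.\]
For quantities $f_i$ attached to the steps, write $\langle f_i\rangle=\E_\Q\sum_{i<M}f_i/\E_\Q M$. The \emph{step} $Z$ of the sample is a random vector with $\Prb(Z=y)=\langle\ind_{u_{i+1}-u_i=y}\rangle$. Its \emph{cost} is $\Gamma=\langle U(u_i,u_{i+1})\rangle$.

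The main example is the \emph{skeleton} of $\gamma(0,z)$, as in Ornstein--Zernike theory \cite{CI}. Here $u_{i+1}$ is the last vertex of the geodesic within distance $m$ of $u_i$, and we stop when $|z-u_M|\le m$. Then $|Z|=m$ and
\begin{equation}\label{eq:skel}
|z|/m-1\le M\le|\gamma(0,z)|/m,\qquad \sum_{i<M}U(u_i,u_{i+1})\le U(0,z)+Cm .
\end{equation}
If $H(\Q|\Prb)\le|z|/m$, the entropy inequality shows that $\E_\Q M$ is of order $|z|/m$. So the skeleton is a sample when $z$ is large.

The first lemma bounds the mean cost of a blurred step. Primes denote independent copies.

\begin{lem}\label{lem:sample}
Consider a sample at scale $m$. Let $r\ge0$, and let $Y_1,\dots,Y_r$ be independent lattice vectors with $|Y_l|\le2m_l$, where $m_l\le m$. Suppose that $N_l=Y_1+\dots+Y_l$ satisfies $|N_l|\le m/2$. Put $Y=Z+N_r+N_r'$ and $\iota_l=1+H(Z+N_l-N_l')-H(N_l)$. For all $\lambda,\lambda_l\in(0,1/K]$,
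\[\tfrac12\E\bar U_m(Y)\le\Gamma+\frac C\lambda\big(\iota_r+\E L_m(\lambda,Y)\big)+\sum_{l=1}^r\Big(4\E\bar U_{m_l}(Y_l)+\frac C{\lambda_l}\big(\iota_{l-1}+\E L_{m_l}(\lambda_l,Y_l)\big)\Big).\]
\end{lem}

The second lemma is where Theorem \ref{thm:var} enters.

\begin{lem}\label{lem:Lambda}
For small $\lambda$, we have $\Lambda(\lambda/4)\le\Lambda(\lambda)/8$ and $\lambda^C\le\Lambda(\lambda)\le C\lambda^{3/2}$.
\end{lem}

The third says that a gain cannot be tried repeatedly at little cost.

\begin{lem}\label{lem:trials}
For every $a\in(0,1)$ there is $\delta>0$ with the following property. Let $\Delta\ge K$, $m\Lambda(1/\Delta)\le1$ and $|y|\le2m$. Suppose that $V\subset\B_{C_1m}$ has pairwise disjoint translates $V+iw$, $i\in\Z$, and that $\E[U(0,w)^+]\le\delta\Delta$. Then the probability that some path $\pi$ from $0$ to $y$ in $V$ has $T(\pi)-h(y)\le-a\Delta$ is less than $a$.
\end{lem}

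We derive the theorem from these lemmas and prove them afterwards.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: caps.} Let $\mathcal C(\ep)=\{v:h(v)=1,\ g(v)\le\ep\}$. For a coordinate function $\phi$, set
\[\theta^\pm(\ep)=\max_{\mathcal C(\ep)}(\pm\phi),\qquad W=\theta^++\theta^- .\]
The functions $\theta^\pm$ are concave and nondecreasing. It suffices to prove $W(\ep)\le\ep^c$ for small $\ep$, uniformly in $h$ and $\phi$. Indeed, let $\mu(x)=\mu(y)=1$ and $\mu(\frac{x+y}2)=1-\ep$ with $\ep\le1/4$. Take $h$ with $h(x+y)=\mu(x+y)$. Then $h(x),h(y)\ge1-2\ep$, so $x/h(x)$ and $y/h(y)$ lie in $\mathcal C(4\ep)$, and $|x-y|\le C\ep^c$.

Suppose instead that $W(\ep)\ge\ep^{o(1)}$ along a sequence of triples $(h,\phi,\ep)$ with $\ep\to0$. All limits are taken along this sequence. Put
\[\Delta_l=64^l,\qquad m_l=\lfloor1/\Lambda(2/\Delta_l)\rfloor .\]
By Lemma \ref{lem:Lambda}, $\Delta_l\le m_l\le\Delta_l^C$ and $m_{l+1}\ge512m_l$ for all $l$ at least some constant $l_0$. Let $\bar k=\lfloor c\log(1/\ep)\rfloor$ with $c$ small. Choose $A\to\infty$ so slowly that $A^3(1+|\log W(\ep)|)=o(\bar k)$, and set $\ep_l=\Delta_l/(Am_l)$. Then $\ep_{l+1}\le\ep_l/8$ and $\ep_{\bar k+1}\ge\ep$. Define the linear forms
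\[\phi_l^\pm(y)=\frac{\pm\phi(y)-\theta^\pm(\ep_l)h(y)}{W(\ep_l)\,m_l},\qquad\text{so that}\qquad\phi_l^++\phi_l^-=-h/m_l .\]
Let $\dev_l=\min\{1,\max\{0,\phi_l^+,\phi_l^-\}\}$.

\emph{Step 2: four families of samples.} For $l_0<l\le\bar k$ we define four samples. In each family, $Z_l$ is the step and $\Gamma_l$ the cost.

\emph{Families $+$ and $-$.} Let $v\in\mathcal C(\ep_l)$ attain $\theta^\pm(\ep_l)$. Take $\Q=\Prb$ and the skeleton at scale $m_l$ towards the integer part of $tv$. We have $g(v)\le\ep_l$ and $\phi^\pm_{l'}(v)\ge0$ for $l'\ge l$. By \eqref{eq:skel}, for $t$ large,
\begin{equation}\label{eq:pm}
\Gamma_l\le C\Delta_l/A,\qquad \E\phi_{l'}^\pm(Z_l)\ge-4^{-\bar k}\quad(l\le l'\le\bar k).
\end{equation}

\emph{Family $0$.} Let $\lambda=1/\Delta_l$. Choose $y_0\ne0$ with $\log\E e^{-\lambda U(0,y_0)}\ge\frac12\Lambda(\lambda)|y_0|$, and let $z$ be a large multiple of $y_0$. The convex function $F(s)=\log\E e^{-sU(0,z)}$ satisfies $F(\lambda)\ge\frac12\Lambda(\lambda)|z|$ by Harris' inequality. Let $\Q$ have density proportional to $e^{-\lambda U(0,z)}$. Then
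\[H(\Q|\Prb)=\lambda F'(\lambda)-F(\lambda)\le F(2\lambda)\le|z|/m_l,\qquad -\lambda\E_\Q U(0,z)=\lambda F'(\lambda)\ge F(\lambda).\]
Take the skeleton at scale $m_l$. Since $\Lambda(\lambda)\ge1/(2m_{l+1})$,
\begin{equation}\label{eq:gain}
\Gamma_l\le-c\,\Delta_l\,m_l/m_{l+1}.
\end{equation}

\emph{Family $*$.} Take $\Q=\Prb$ and $M=1$, and let $u_1$ attain the maximum in
\[S_l=\max\big\{A\Delta_l\dev_l(x)-U(0,x):\ |x|\le(C_1+2)m_l\big\}\ge0 .\]
Then $\Gamma_l\le A\Delta_l$. This is a sample at scale $(C_1+2)m_l$. For this family, the subscript $m_l$ in $U$, $\bar U$ and $L$ stands for $(C_1+2)m_l$, which only changes constants.

In each family, define $N_{l_0}=0$ and, with independent summands,
\[Y_l=Z_l+N_{l-1}'+N_{l-1}'',\qquad N_l=Y_l+N_{l-1}.\]
Then $|N_l|$ is at most twice the scale of the $l$-th sample, so $H(N_l)\le Cl$, and $H(N_l)$ is nondecreasing. In the families $\pm$ we have $|Y_l|\ge m_l/2$. For $l'<l$, the vector $N_l$ is an independent sum containing $Z_l$ and two copies of $N_{l'}$. Hence \eqref{eq:ruzsa} gives
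\begin{equation}\label{eq:info}
H(Z_l+N_{l'}-N'_{l'})-H(N_{l'})\le2\big(H(N_l)-H(N_{l'})\big).
\end{equation}

\emph{Step 3: a good scale.} Let $\mathsf H_l$ be $\log m_l$ plus the sum of the four entropies $H(N_l)$. It is nondecreasing and at most $C\bar k$. By the maximal inequality, for a large constant $D$, all but $\bar k/8$ indices $k<\bar k$ satisfy
\begin{equation}\label{eq:good}
\mathsf H_{k+1}-\mathsf H_l\le D(k+1-l)\qquad\text{for all }l_0\le l\le k .
\end{equation}
By the choice of $A$, all but $o(\bar k)$ indices satisfy $W(\ep_{k+1})\ge(1-A^{-3}/2)W(\ep_k)$. Fix $k\in[\bar k/2,\bar k)$ with both properties. Write $\Delta,m,\phi^\pm,\dev,S$ for the objects at level $k$. We claim that
\begin{equation}\label{eq:flat}
\phi^\pm(y)\le\frac{g(y)}{A^2\Delta}\qquad\text{for all }y .
\end{equation}
By concavity, $\theta^\pm(s)\le\theta^\pm(\ep_k)+A^{-3}W(\ep_k)s/\ep_k$ for all $s\ge0$. If $h(y)>0$, taking $s=g(y)/h(y)$ gives \eqref{eq:flat}. If $h(y)\le0$, then $g(y)\ge c|y|$, and \eqref{eq:flat} follows from $A^3\ep_k/W(\ep_k)\to0$.

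Let $\beta=A$ for the family $*$ and $\beta=1$ for the others, and put $b_l=\E\bar U_{m_l}(Y_l)$. Apply Lemma \ref{lem:sample} at level $l\le k$, with $\lambda=1/\Delta_l$ and $\lambda_{l'}=1/\Delta_{l'}$. The terms $L$ are bounded, so \eqref{eq:info} and \eqref{eq:good} give
\[b_l\le8\sum_{l'<l}b_{l'}+C\beta\sum_{l'\le l}\Delta_{l'}(k+1-l').\]
The last sum is at most $C2^k32^l$. By induction on $l$, $b_l\le C\beta2^k32^l$, that is,
\begin{equation}\label{eq:b}
b_{k-j}\le C\beta\,32^{-j}\Delta .
\end{equation}
For $j\ge1$ and $p\ge0$, set $Y_{k,j}=Z_k+N_{k-j}+N'_{k-j}$ and $L_p(y)=L_m(64^p/\Delta,y)$. By \eqref{eq:good}, $L_p$ is bounded for each fixed $p$. Lemma \ref{lem:sample} and \eqref{eq:b} give the main estimate
\begin{equation}\label{eq:main}
\tfrac12\E\bar U_m(Y_{k,j})-\Gamma_k\le C\beta\,32^{-j}\Delta+C\,64^{-p}\Delta\big(j+\E L_p(Y_{k,j})\big).
\end{equation}

\emph{Step 4: cheap paths are thin.} Use the family $*$ with $p=0$ and $j=\lceil\log A\rceil$. By \eqref{eq:flat}, $|\phi^\pm(y)|\le g(y)/(A^2\Delta)+C|y|/m$. With \eqref{eq:b} this gives $\E|\phi^\pm(N_{k-j})|\le C/A$. Also $A\Delta\dev(y)\le g(y)/A\le\frac12\bar U_m(y)$. Therefore
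\[\E S=A\Delta\,\E\dev(Z_k)-\Gamma_k\le\tfrac12\E\bar U_m(Y_{k,j})-\Gamma_k+C\Delta\le C\Delta\log A .\]
So $S\le\sqrt A\,\Delta$ with probability tending to $1$. Let $|y|\le2m$. By lattice symmetry, the same bound holds with $U(y-x,y)$ in place of $U(0,x)$.

Suppose both bounds hold, and let $\pi$ be a path from $0$ to $y$ in $\B_{C_1m}$ with $T(\pi)\le h(y)$. Each vertex $x$ of $\pi$ has $U(0,x)+U(x,y)\le0$, hence $\dev(x)+\dev(y-x)\le2/\sqrt A$. It follows that
\begin{equation}\label{eq:thin}
|\phi^+(x)|\le2/\sqrt A+|\phi^+(y)|\qquad\text{for all }x\in\pi .
\end{equation}

\emph{Step 5: thin paths do not gain.} Fix $j$. In the family $\pm$, let $Y$ be $Y_{k,j}$ or $Y_{k-j}$. By \eqref{eq:b} and \eqref{eq:main}, $\E g(Y)\le Cj\Delta$. Since $Y$ is a sum of at most $3^{\bar k}$ steps, \eqref{eq:pm} gives $\E\phi^\pm(Y)\ge-o(1)$. With \eqref{eq:flat} we obtain
\begin{equation}\label{eq:dir}
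\E|\phi^\pm(Y)|\to0 .
\end{equation}
We can thus choose a value $w$ of $Y_{k-j}$ in the family $-$ with $\bar U_{m_{k-j}}(w)\le2b_{k-j}$ and $\phi^-(w)\to0$. Using $x^-\le\lambda^{-1}e^{-\lambda x}$, we get
\[\E[U(0,w)^+]\le2b_{k-j}+C\Delta_{k-j}\le C32^{-j}\Delta .\]
Moreover $h(w)=\mu(w)-g(w)\ge cm_{k-j}$, and $m_{k-j}/m$ is bounded below by \eqref{eq:good}. So $\phi^+(w)=-h(w)/m-\phi^-(w)$ stays away from $0$.

Now let $y$ be any sequence with $|y|\le2m$ and $\phi^+(y)\to0$. Let $V$ be the part of $\B_{C_1m}$ defined by \eqref{eq:thin}. Its translates by multiples of $w$ are eventually disjoint. As $j$ is arbitrary, Step 4 and Lemma \ref{lem:trials} give
\begin{equation}\label{eq:nogain}
\Prb(U_m(0,y)\le-a\Delta)\to0\qquad\text{for every }a>0 .
\end{equation}
Since $L_{p+1}$ is bounded, this implies $L_p(y)\to0$ for each $p$.

\emph{Step 6: conclusion.} In the family $+$, Step 5 and \eqref{eq:dir} show that $\E L_p(Y_{k,j})\to0$, and $\Gamma_k=o(\Delta)$ by \eqref{eq:pm}. Pass to the limit in \eqref{eq:main} and then let $p\to\infty$. We find
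\[\limsup\E\bar U_m(Y_{k,j})/\Delta\le C32^{-j}.\]
Choose a value $y'$ of $Y_{k,j}$ with $\bar U_m(y')\le C32^{-j}\Delta$ and $\phi^+(y')\to0$. Then $|y'|\ge m/2$, and $\E[U_m(0,y')^-]\le64^{-p}\Delta\,e^{L_p(y')}$ for every $p$. So $w=(4C_1+4)y'$ eventually satisfies $\E[U(0,w)^+]\le C32^{-j}\Delta$, and the translates of the whole box $\B_{C_1m}$ by multiples of $w$ are disjoint.

By Lemma \ref{lem:trials}, \eqref{eq:nogain} now holds for \emph{every} sequence $|y|\le2m$. Hence $\sup_{|y|\le2m}L_p(y)\to0$. Apply \eqref{eq:main} to the family $0$, pass to the limit, and let $p$ and then $j$ tend to infinity. This gives $\liminf\Gamma_k/\Delta\ge0$. But $\Gamma_k\le-c\Delta$ by \eqref{eq:gain} and \eqref{eq:good}, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sample}]
Attach to each $u_i$ two independent copies $(Y^\pm_{i,l})_l$ of $(Y_l)_l$. Put
\[u_i^{\pm,l}=u_i\pm(Y^\pm_{i,1}+\dots+Y^\pm_{i,l}),\qquad\mathsf x^{\pm,l}=(u_i^{\pm,l})_{0\le i\le M}.\]
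Encode $\mathsf x^{\pm,l}$ by $M$, its first point and its increments. By concavity of entropy,
\[H(\mathsf x^{\pm,l})\le H(M)+H(N_l)+\E_\Q M\cdot H(Z+N_l-N_l').\]
Its entropy given $\omega$ is $(\E_\Q M+1)H(N_l)$. Hence $I(\omega;\mathsf x^{\pm,l})\le C\iota_l\E_\Q M$. The same bound holds for the pair $(\mathsf x^{-,l},\mathsf x^{+,l})$, whose components are independent given $\omega$. It also holds after adjoining the fresh vectors $Y^\pm_{i,l+1}$.

Let $\mathsf x$ be any of these variables. Suppose that, for fixed $\mathsf x$, the function $f_i$ depends only on the weights within distance $(C_1+2)m$ of the $i$-th or $(i+1)$-th point of $\mathsf x$, and that $\log\E e^{f_i}\le L_i(\mathsf x)$ under $\Prb$. The $u_i$ are separated, so the indices split into $C_2$ classes with disjoint supports, where $C_2$ is a constant. By H\"older's inequality, $\E\exp(C_2^{-1}\sum_i(f_i-L_i))\le1$. The joint law of $(\omega,\mathsf x)$ has relative entropy $H(\Q|\Prb)+I(\omega;\mathsf x)$ with respect to the product of $\Prb$ and the law of $\mathsf x$. The entropy inequality therefore gives
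\begin{equation}\label{eq:transport}
\langle f_i\rangle\le\langle L_i\rangle+C\iota_l .
\end{equation}

Let $T_m(x,y)$ be the restricted travel time. Let $\mathcal E(x,y)$ equal $T_m(x,y)$ if some path from $x$ reaches the boundary of $x+\B_{C_1m}$ within that time, and $0$ otherwise. Then $\mathcal E$ is local and $U_m\le U+\mathcal E$. Now $T_m$ is at most a sum of $2dm$ weights. By Lemma \ref{lem:peierls}, reaching the boundary takes time at least $aC_1m$, except with probability $2e^{-C_1m}$. By Cauchy--Schwarz, $\E e^{c\mathcal E}\le2$ if $C_1$ is large. The triangle inequality gives
\begin{align*}
U_m(u_i^{-,r},u_{i+1}^{+,r})\le{}&\mathcal E(u_i^{-,r},u_{i+1}^{+,r})+U(u_i,u_{i+1})\\
&+\sum_{l=1}^r\Big(U_{m_l}(u_i^{-,l},u_i^{-,l-1})+U_{m_l}(u_{i+1}^{+,l-1},u_{i+1}^{+,l})\Big).
\end{align*}
Average with $\langle\cdot\rangle$. The displacement on the left has the law of $Y$, and those in the $l$-th term have the law of $Y_l$. Now apply \eqref{eq:transport} three ways: to the left side with the first bound of Lemma \ref{lem:conv}, to $c\mathcal E$, and to the $l$-th term with the second bound of Lemma \ref{lem:conv} and the points of level $l-1$.
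\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Lambda}]
The first bound of Lemma \ref{lem:conv}, applied in growing boxes, gives $\Lambda(\lambda/4)\le\Lambda(\lambda)/8$. Since $\Lambda(1/K)\le C$, iteration gives the upper bound.

Let $m\ge2$ satisfy $m\Lambda(\lambda)\le1$. Take the skeleton under $\Prb$ towards a far point in a direction where $g$ vanishes, so that $\Gamma\le1$. Lemma \ref{lem:sample} with $r=0$ yields $y$ with $|y|=m$ and $\bar U_m(y)\le C\lambda^{-1}\log m$. Lemma \ref{lem:conv} controls the upper tail of $U(0,y)$, and the definition of $\Lambda$ controls the lower tail. Thus $\Var T(0,y)\le C\lambda^{-2}\log^2m$. By Theorem \ref{thm:var}, $m\le\lambda^{-C}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trials}]
Suppose the probability is at least $a$. The first bound of Lemma \ref{lem:conv} gives $\bar U_m(y)\le C_a\Delta$. The second then gives $\|U_m(0,y)^+\|_{L^2}\le C_a\Delta$. For each $0\le i<\ell$, one can go from $0$ to $\ell w+y$ by $i$ steps $w$, one step $y$ and $\ell-i$ steps $w$. The $\ell$ trials in the sets $V+iw$ are independent. Hence
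\begin{align*}
0\le\E U(0,\ell w+y)&\le2\ell\delta\Delta+\E\min_{i<\ell}U(iw,iw+y)\\
&\le\Delta\Big(2\ell\delta-a\big(1-(1-a)^\ell\big)+C_a(1-a)^{\ell/2}\Big).
\end{align*}
This is false for $\ell$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geo}}
We follow \cite{Ne,HN}. Write $\hat x=x/\mu(x)$. If $\mu(x)\le\mu(y)$, then $x+y=\mu(x)(\hat x+\hat y)+(\mu(y)-\mu(x))\hat y$. Theorem \ref{thm:main} thus gives, for all nonzero $x,y$,
\[\mu(x)+\mu(y)-\mu(x+y)\ge c\min(|x|,|y|)\,|\hat x-\hat y|^\kappa .\]
Let $n=|z|$ and assume \eqref{eq:shape}. Then $\gamma(0,z)$ stays in $\B_{n^{1.1}}$. For $x$ on it and $y=z-x$, the left side above is at most $3n^{0.6}$. The distance from $x$ to $[0,z]$ is at most $C\min(|x|,|y|)|\hat x-\hat y|\le Cn^{1-0.4/\kappa}$. This proves (a).

By Borel--Cantelli, the conclusion of (a) holds almost surely for all but finitely many $z$. Let $x$ be far from $0$ and lie on $\gamma(0,z)$. Go from $x$ to $z$ through the successive points of this geodesic at which the norm has doubled. By (a), the angle between two successive points $x'$ and $x''$ is $O(|x'|^{\xi-1})$. Summing, the angle between $x$ and $z$ is $O(|x|^{\xi-1})$, uniformly in $z$. This gives (b). It also shows that any subsequential limit of $\gamma(0,z_i)$, with $|z_i|\to\infty$ and $z_i/|z_i|\to u$, has direction $u$, which gives (c). Other starting vertices are handled by translation.\qed

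\subsection{Proof of Theorem \ref{thm:var}}
The notation of this subsection is independent of the previous ones. Suppose that $\Var T(0,z)\le|z|^{o(1)}$ along a sequence $|z|\to\infty$. Let $n=\mu(z)$, and let $h\le\mu$ be a linear form with $h(z)=n$. We call $h$ the height. Choose $q\to\infty$ and integers $J\to\infty$ such that
\[\Var T(0,z)=o(q^2),\qquad J\log q=o(\log n).\]
From now on, paths are self-avoiding and stay in $\B=\B_{n^{1.1}}$. Let $\gamma$ be the optimal such path from $0$ to $z$, and $T$ its time. The restriction changes the variance by $o(1)$.

Let $\cA$ be the event that \eqref{eq:shape} holds, that $|\omega_e|\le\log n$ in $\B$, and that all paths with at least $\log^2n$ edges satisfy the bounds of Lemma \ref{lem:peierls}. Then $\Prb(\cA^c)\le e^{-c\log^2n}$, so $\cA^c$ contributes $o(1)$ to the expectations below.

Put $w=n^{0.7}$ and $N=\lfloor n/w\rfloor$. \emph{Layer} $t$ consists of the edges whose lower endpoint has height in $[tw,(t+1)w)$. A path from $0$ to $z$ is \emph{almost optimal} if its time is at most $T+n^{0.6}$. On $\cA$, its portion from $x$ to $y$ has time at most $h(y-x)+4n^{0.6}$. So it never loses more than $4n^{0.6}$ in height, and its time and number of edges in $j$ consecutive layers are at most $Cjw$.

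For an interval $I$ of layers, define the gap
\[G(I)=\min\{T(\pi)+T(\pi')\}-2T ,\]
where $\pi,\pi'$ go from $0$ to $z$ and share no edge in $I$. It is nondecreasing in $I$. Let $\bar G(I)$ be the point of $[1/q,q]$ closest to $G(I)$.

Choose independent uniform integers $k\in[\frac13\log_2N,\frac23\log_2N]$ and $s\in[N/4,3N/4]$. Set
\[R=2^k,\quad r=Rw,\quad X_1=[s,s+R),\quad X_2=X_1+2^{J+3}R,\quad G=G([s-4^JR,s+4^JR]),\]
and define $\bar G$ accordingly. For $X\in\{X_1,X_2\}$, let $X^+=(X-R)\cup X\cup(X+R)$. A sequence of events depending on $(\omega,k,s)$ is \emph{negligible} if its probability tends to $0$.

Let $\gamma_t$ be the first vertex of $\gamma$ with height at least $tw$. Let $\cF_t$ be generated by the layers below $t$. For $t\le t'$, set
\[\rho_{t,t'}=\Prb(\gamma_t=x\mid\cF_{t'})\big|_{x=\gamma_t},\qquad F_{t,t'}(y)=\Prb(G\le y\mid\cF_{t'},\gamma_t).\]
Finally, let $d_X(e)$ be the infimum of $\|v\|_2$ over $v$ supported in $X$ such that some optimal path of $\omega+v$ avoids $e$, truncated at $1$. It is $1$-Lipschitz in the coordinates of $X$.

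\begin{lem}\label{lem:robust}
There is $c_1>0$ such that, for $X\in\{X_1,X_2\}$, the number of edges of $\gamma$ in $X^+$ with $d_X(e)<c_1\bar G/\sqrt r$, divided by $r$, tends to $0$ in $L^1$. Moreover, $\{G\notin[1/q,q]\}$ is negligible.
\end{lem}

The next lemma slows the geodesic in one slab while avoiding any prescribed negligible event.

\begin{lem}\label{lem:move}
There is $c_2\in(0,1)$ with the following property. Let $X\in\{X_1,X_2\}$ and let $E$ be negligible. For $\omega$ outside a negligible event, there exist $\omega',\omega''\notin E$, equal to $\omega$ outside $X$, such that:
\begin{enumerate}
\item[(i)] the three configurations have the same $\gamma_t$ for all $t\notin X^+$;
\item[(ii)] $G(\omega'')\le(1-c_2)G(\omega)$;
\item[(iii)] for $t$ above $X^+$ and $t'\ge t$, we have $\rho_{t,t'}(\omega'')/\rho_{t,t'}(\omega')\le1-F_{t,t'}(c_2G)(\omega')+1/n$.
\end{enumerate}
\end{lem}

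The last lemma expresses the rigidity of the likelihood. A \emph{random pair} $(m,t)$ is obtained by taking $m=2^jR$ with $j$ uniform in $\{1,\dots,J\}$, and then $t$ uniform in $[s-2m,s-m)$. Write $\mathrm{Av}$ for the average over this pair, and set
\[\Xi_m(t)=\log\rho_{t+4m,t+5m}-\log\rho_{t,t+m},\qquad \Phi=\mathrm{Av}\big[\arctan\Xi_m(t)-\arctan\Xi_m(t-5m)\big].\]

\begin{lem}\label{lem:rigid}
We have $\E\,\mathrm{Av}|\Xi_m(t)|\le C$ and $\E\Phi^2\le C/J$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:var}]
A conditional distribution function, evaluated at the variable itself, is stochastically larger than a uniform variable. So the event
\[E_0=\Big\{\mathrm{Av}\,\ind\big\{F_{t+4m,t+5m}(G)\le J^{-1/10}\big\}>1/4\Big\}\]
is negligible. Fix $p$ with $(1-c_2)^p\le c_2$. Apply Lemma \ref{lem:move} $p$ times in $X_2$, each time taking for $E$ the exceptional event of the previous application. Outside a negligible event, we get $\omega^*\notin E_0$ with $G(\omega^*)\le c_2G(\omega)$. All levels $t+5m$ lie below $X_2^+$, so $\omega^*$ and $\omega$ have the same functions $F_{t+4m,t+5m}$. Hence the event $E_1$, defined like $E_0$ with $c_2G$ in place of $G$, is negligible.

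Let $E$ be the union of $E_1$, of $\{|\Phi|>J^{-1/3}\}$, and of $\{\mathrm{Av}\,\ind\{|\Xi_m(t)|>J^{1/20}\}>1/4\}$. It is negligible by Lemma \ref{lem:rigid}. Lemma \ref{lem:move} in $X_1$ provides $\omega',\omega''\notin E$.

By (i), these configurations have the same $\rho_{t,t+m}$ and the same $\Xi_m(t-5m)$, which involve only layers below $s$. By (iii), passing from $\omega'$ to $\omega''$ raises no $\Xi_m(t)$ by more than $1/n$. For at least half of the pairs, it lowers $\Xi_m(t)$ by at least $J^{-1/10}/2$, starting from a value in $[-J^{1/20},J^{1/20}]$. Therefore
\[\Phi(\omega'')\le\Phi(\omega')-cJ^{-1/5}+1/n .\]
This contradicts $|\Phi(\omega')|,|\Phi(\omega'')|\le J^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
The vertex $\gamma_{t+4m}$ and $\cF_{t+4m}$ determine the earlier part of $\gamma$, and so $\gamma_t$. Thus
\[\Xi_m(t)\le Y:=\log(\rho_{t,t+5m}/\rho_{t,t+m}).\]
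Since $\E e^{-Y}\le1$,
\[\E[\Xi_m(t)^+]\le1+\E Y=1+H(\gamma_t\mid\cF_{t+m})-H(\gamma_t\mid\cF_{t+5m}).\]
For fixed $t$, these entropy differences sum over dyadic $m$ to at most $3\log|\B|\le C\log N$. For fixed $m$, the sum of $\E\,\Xi_m(t)$ over an interval of values of $t$ telescopes and is $O(m\log n)$. So the average of $\E|\Xi_m(t)|$ over $\log_2m\in[1,\frac34\log_2N]$ and $t\in[N/5,4N/5]$ is bounded. The law of the random pair has a bounded density with respect to this average, which proves the first bound.

Fix $\omega$ and $k$, and write $\Phi=J^{-1}\sum_m\Phi_m(s)$. The function $\Phi_m$ is bounded and $C/m$-Lipschitz in $s$, and its sum over any interval is $O(m)$. Summation by parts gives $|\sum_s\Phi_m\Phi_{m'}|\le CNm/m'$ for $m\le m'$. The second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:robust}]
For $e\in\gamma$, let $\gap(e)$ be the least time of a path avoiding $e$, minus $T$. Given the other weights, there is a threshold $\vartheta$ such that $e\in\gamma$ if and only if $t_e<\vartheta$, and then $\gap(e)=\vartheta-t_e$. Hence, for each $L$,
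\[\Prb(e\in\gamma,\ |\omega_e|\le L,\ \gap(e)<1/q)\le C_L\,\Prb(e\in\gamma)/q .\]
On $\cA$, at most $Cn/L^2$ edges of $\gamma$ have $|\omega_e|>L$. So the expected number of edges of $\gamma$ with $\gap(e)<1/q$ is $o(n)$. Averaging over $s$, the number in $X^+$, divided by $r$, tends to $0$ in $L^1$. Since $G\ge\gap(e)$ for every edge $e$ of $\gamma$ in $X$, the event $\{G<1/q\}$ is negligible.

Call layer $t$ \emph{regular} if, for all $0\le i\le k$, both intervals $I=[t+3,t+2+2^i]$ and $I=[t-2-2^i,t-3]$ satisfy
\[\bar G(I)\ge\tfrac12\,2^{-(k-i)/2}\,\bar G .\]
We claim that a uniform $t\in X^+$ is regular with probability tending to $1$. Up to $o(1)$ in total variation, $t$ is uniform and independent of $k$. For fixed $t$ and either family of intervals, $\ell_i=\log_2\bar G(I)$ is nondecreasing in $i$ with total increase at most $2\log_2q$. By the maximal inequality, $\ell_k-\ell_i\le(k-i)/2$ for all $i\le k$, except for $O(\log q)=o(\log N)$ values of $k$.

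It remains to bound the nonnegative variable $\log_2\bar G-\ell_k$. Shifting an interval by $O(4^JR)=o(N/\log q)$ changes the mean of $\log\bar G(I)$ by $o(1)$. The average over $k$ then telescopes, so this variable has mean $O(J\log q/\log N)+o(1)\to0$. The claim follows.

Work on $\cA$. Let $e\in\gamma$ lie in a regular layer $t$ and have $\gap(e)\ge1/q$. Suppose that $v$ is supported in $X$, that $\|v\|_2\le q/\sqrt r$, and that an optimal path $\tilde\gamma$ of $\omega+v$ avoids $e$. By \eqref{eq:lip}, $\tilde\gamma$ is almost optimal for $\omega$. Let $y$ be the first vertex of $\tilde\gamma$ that lies on $\gamma$ after $e$. Let $x$ be the last vertex of $\tilde\gamma$ before $y$ that lies on $\gamma$. Replacing $\gamma[x,y]$ by $\tilde\gamma[x,y]$ gives a path $\pi$ avoiding $e$. Put $j=\max(1,\lfloor h(y)/w\rfloor-\lfloor h(x)/w\rfloor)$. Since $\tilde\gamma[x,y]$ is optimal for $\omega+v$, \eqref{eq:lip} gives
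\[T(\pi)-T\le C\|v\|_2\sqrt{w\min(j,R)} .\]
The left side is at least $1/q$. If $j<20$, this forces $\|v\|_2\ge c/(q\sqrt w)>q/\sqrt r$, which is excluded. If $j\ge20$, then $\pi$ and $\gamma$ share no edge in one of the intervals $I$ above, with $2^i\ge\min(j,R)/8$. Then
\[T(\pi)-T\ge\max(G(I),1/q)\ge c\,\bar G\sqrt{\min(j,R)/R},\]
so $\|v\|_2\ge c\,\bar G/\sqrt r$. This proves the first assertion.

We now introduce the rotation, which is also used in the next proof. Fix $\ep\in(0,1)$. Let $\eta$ be the power of $2$ with $\eta\le\bar G<2\eta$, and set $\theta=\ep\eta/\sqrt r$. Call $e$ \emph{stable} if $d_X(e)>c_1\eta/(2\sqrt r)$ in $\omega^\alpha$ for all $\alpha\in[0,\theta]$. For each possible value of $\eta$, apply \eqref{eq:rot} to $d_X(e)$ and the interval $[c_1\eta/(2\sqrt r),c_1\eta/\sqrt r]$. These intervals have disjoint interiors, and $d_X(e)>0$ implies $e\in\gamma$. Summing over $\eta$ and $e$ gives
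\begin{equation}\label{eq:stable}
\E\big[r^{-1}\#\{\text{unstable edges of }\gamma\text{ in }X^+\}\big]\le C\ep+o(1).
\end{equation}

Take $X=X_1$, and let $\sigma=(e_1,\dots,e_{u_0})$ be the portion of $\gamma$ from $\gamma_{s+1}$ to $\gamma_{s+R-1}$. On $\cA$ it lies in $X$ and $cr\le u_0\le Cr$. Call $e$ \emph{moderate} if $|\omega_e|\le L$. We fix the constant $L$ so that, on $\cA$, at most $u_0/8$ edges of $\sigma$ are not moderate. With probability $1-o(1)$, no coordinate moves by more than $1/2$ during the rotation.

Suppose that $\Prb(G>q)\ge p>0$ along a subsequence. For $\ep$ small, with probability at least $p/2$ we have $\eta>q/2$ and at least $cr$ edges of $\sigma$ are stable and moderate. On this event, $\langle\nabla_XT(\omega),\nabla_XT(\omega^\alpha)\rangle\ge cr$ for all $\alpha\le\ep q/(2\sqrt r)$. The scalar product is always nonnegative. So \eqref{eq:cov}, averaged over $(k,s)$, gives $\Var T\ge cp\ep^2q^2$. This contradicts the choice of $q$.
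\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:move}]
We treat $X=X_1$; the other case is the same after a shift. Enlarge $E$ to contain $\cA^c$, the configurations with ties, and those for which $\Prb(\cA^c\mid\cF_{t'})>\rho_{t,t'}/n$ for some $t\le t'$. It stays negligible because $\Prb(\rho_{t,t'}\le x)\le x|\B|$. We may assume that $\omega\notin E$ and $1/q\le G\le q$.

For each $\ep$ we construct a random pair that has the required properties with probability $1-o_\ep(1)-o(1)$, where $o_\ep(1)\to0$ as $\ep\to0$. The constant $c_2$ will not depend on $\ep$, so this proves the lemma. We keep $\eta,\theta,\sigma$ from the previous proof.

\emph{Construction.} By the maximal inequality, at least $u_0/4$ indices $u\ge u_0/2$ satisfy:
\begin{enumerate}
\item[(S1)] for every $m\le u$, at least half of $e_{u-m+1},\dots,e_u$ are moderate.
\end{enumerate}
Choose $u$ uniformly among them, independently of the noise $\zeta$. Set
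\[S=\{e_1,\dots,e_u\},\quad v=c_3\eta r^{-1}\ind_S,\quad\omega'=\omega^\theta,\quad\omega_\tau=\omega'+\tau v\ \ (0\le\tau\le1),\quad\omega''=\omega_1 .\]
The constant $c_3$ is small enough that $\|v\|_2\le c_1\eta/(2\sqrt r)$. So stable edges belong to every optimal path throughout the rotation and the shift. Their order along it is preserved, since their arrival times are continuous and distinct.

Fix small constants $c_4,c_5$. With probability $1-o_\ep(1)-o(1)$:
\begin{enumerate}
\item[(S2)] for every $m\le u$, the sum of $1+\psi(\omega_e+1)$ over the unstable edges among $e_{u-m+1},\dots,e_u$ is at most $c_4m$;
\item[(S3)] each of $X\pm R$ contains a stable edge at least three layers from its ends, and no coordinate moves by more than $1$;
\item[(S4)] $|G(\omega')-G(\omega)|\le c_5\eta$.
\end{enumerate}
Property (S3) follows from \eqref{eq:stable}. For (S2), the event $\{e\in\gamma\}$ is decreasing in $\omega_e$. So the edges of $\gamma$ with $\omega_e>L'$ contribute at most $o_{L'}(1)n$ in mean to $\sum(1+\psi(\omega_e+1))$, where $o_{L'}(1)\to0$ as $L'\to\infty$. With \eqref{eq:stable}, the sum over all unstable edges of $\sigma$, divided by $r$, has mean $o_\ep(1)+o(1)$. Now apply the maximal inequality.

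For (S4), if $G\le3q$ and $\cA$ holds, the paths defining $G$ are almost optimal, so $\|\nabla_XG\|_2\le C\sqrt r$. Apply \eqref{eq:rot} to a bounded number of intervals of length $c_5\eta/3$ in $[\eta/2,3\eta]$, and sum over $\eta$. The failure probability is at most $C\ep/c_5+o(1)$.

\emph{Proof of (ii).} Let $\Sigma$ be the total increase of the weights from $\omega'$ to $\omega''$. By (S1), (S2) and $\psi'\le C(1+\psi)$, for $c_3$ and $c_4$ small we have $c_6\eta\le\Sigma\le\eta/8$, and the stable edges carry at least $0.9\Sigma$ of it. So $T$ increases by at least $0.9\Sigma$. The total time of two paths that share no edge in $X$ increases by at most $\Sigma$. Hence
\begin{equation}\label{eq:drop}
G(\omega')-2\Sigma\le G(\omega'')\le G(\omega')-0.8\Sigma .
\end{equation}
With $c_5=c_6/2$ and $c_2=c_6/10$, we get (ii) and $0.8\Sigma>c_2G(\omega')$. Also $G(\omega')$ and $G(\omega'')$ lie in $[\eta/2,3\eta]$.

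\emph{The pair avoids $E$.} Let $E_\eta=E\cap\{G\in[\eta/2,3\eta]\}$. For each fixed value of $\eta$, the rotation preserves $\Prb$. Summing over these values gives $\Prb(\omega'\in E_\eta)\le3\Prb(E)\to0$. Given $\omega$ and $u$, the configuration $\omega''$ is obtained by shifting the Gaussian vector $\zeta$ by $v/\sin\theta$, whose norm is at most $C/\ep$. The Cameron--Martin formula gives $\Prb(\omega''\in E_\eta)\le\ep+C_\ep\Prb(\omega'\in E_\eta)$.

\emph{Proof of (i).} The optimal path of $\omega_\tau$ is almost optimal for $\omega'\in\cA$ and contains the two stable edges of (S3). Before the first and after the second, both it and $\gamma$ avoid $X$. These portions are therefore the same. This proves (i), and shows that $\gamma_t$ does not depend on $\tau$ for $t\notin X^+$.

\emph{Proof of (iii).} Fix $t\le t'$ with $t$ above $X^+$, and let $x=\gamma_t$. A \emph{low geodesic} is an optimal path from $0$ among those whose vertices, except possibly the last, have height below $tw$. Almost surely, low geodesics are unique in $\omega_\tau$ for almost every $\tau$. The low geodesic $\pi$ to $x$ contains all stable edges of $S$. Give each $e\in S$ the mass $\psi'(\omega_{\tau,e})$. We claim that no low geodesic $\pi'$ has more mass than $\pi$.

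This is clear if $\pi'\cap S\subset\pi$. Otherwise, let $e_i$ be the first edge of $S$ in $\pi'\setminus\pi$, and put $m=u-i+1$. This edge is unstable, so $c_4m\ge1$. By (S2), the mass of $\pi'\setminus\pi$ is at most $Cc_4m$. Let $e_j$ be the first stable edge after $e_i$, and $y'$ its initial vertex on $\sigma$. By (S2), $y'$ is joined to $e_i$ in time at most $c_4m$.

The paths $\pi$ and $\pi'$ coincide up to their last common vertex $y$, and $e_i$ comes after $y$ on $\pi'$. So the arrival time at $y$ exceeds that at $y'$ by at most $c_4m$. The stable edges after $e_j$ follow $y'$ on $\pi$. Those that also belong to $\pi'$ thus have total time at most $c_4m$, and at most $Cc_4m$ of them are moderate. By (S1) and (S2), $\pi\setminus\pi'$ contains at least $m/2-Cc_4m$ moderate edges of $S$. For $c_4$ small, their mass exceeds $Cc_4m$. This proves the claim.

Now resample the layers from $t'$ upwards, in the same way for all $\tau$, and call the result $\tilde\omega_\tau$. Suppose that $\tilde\omega_0\in\cA$. The optimal path of $\tilde\omega_\tau$ is almost optimal for $\tilde\omega_0$, so it uses no edge of $S$ after reaching height $tw$. The $\tau$-derivative of its time is therefore $c_3\eta/r$ times the mass of a low geodesic.

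Let $T^x_\tau$ be the time of the low geodesic to $x$ plus the least time from $x$ to $z$. Its derivative is at least $c_3\eta/r$ times the mass of $\pi$. By the claim, the nonnegative function $T^x_\tau-T(\tilde\omega_\tau)$ is nondecreasing in $\tau$. Consequently, up to null sets,
\[\gamma_t(\tilde\omega_1)=x\quad\Longrightarrow\quad\gamma_t(\tilde\omega_0)=x .\]
If $\gamma_t(\tilde\omega_1)=x$, the optimal path of $\tilde\omega_1$ also contains the stable edges of $S$. The argument for \eqref{eq:drop} then gives $0\le G(\tilde\omega_1)\le G(\tilde\omega_0)-0.8\Sigma$, so $G(\tilde\omega_0)>c_2G(\omega')$. Integrating over the resampled layers,
\[\rho_{t,t'}(\omega'')\le\rho_{t,t'}(\omega')\big(1-F_{t,t'}(c_2G)(\omega')\big)+\Prb(\cA^c\mid\cF_{t'})(\omega').\]
Since $\omega'\notin E$, the last term is at most $\rho_{t,t'}(\omega')/n$. This proves (iii).
\end{proof}

\end{document}
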